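\documentclass{article}

\title{Sharp Bounds on the Dimension of Points on a Line in $\mathbb{R}^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{obs}[thm]{Observation}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\ve}{\varepsilon}
\newcommand{\uhr}{{\upharpoonright}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\U}{\mathcal{U}}

\begin{document}
\maketitle

\begin{abstract}
We prove a lower bound on the effective Hausdorff dimension of the point $(x,ax+b)\in\R^n$, for $a,b\in\R^{n-1}$ and $x\in\R$, that is sharp relative to oracles in every dimension $n$. As an application, we determine the minimum (classical) Hausdorff dimension of an $(s,t)$-Furstenberg set of lines in $\R^n$, for all $n$, $s$, and $t$.
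\end{abstract}

\section{Introduction}\label{sec:intro}

This paper uses Kolmogorov complexity to carry sharp information about points and lines from the plane to Euclidean spaces of every dimension, with both algorithmic and classical consequences.

The \emph{effective Hausdorff dimension} $\dim(z)$ of a point $z\in\R^n$ is the lower asymptotic rate at which information is needed to approximate $z$~\cite{Lutz03,Mayo02}. N. Lutz and Stull~\cite{LutStu20} asked how small this rate can be for a point on a given line. They proved that, for all $a,b,x\in\R$,
\begin{equation}\label{eq:LS}
\dim(x,ax+b)\geq\dim^{a,b}(x)+\min\big\{\dim(a,b),\,\dim^{a,b}(x)\big\}\,,
\end{equation}
where the superscript denotes oracle access to $(a,b)$. They concluded that the points of a planar line cannot all have the same dimension, and Stull~\cite{Stul21} later showed that these dimensions always fill a unit interval.

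Through the \emph{point-to-set principle} of J. Lutz and N. Lutz~\cite{LutLut18}, inequalities like (\ref{eq:LS}) give bounds for Furstenberg sets. A set $E\subseteq\R^n$ is an \emph{$(s,t)$-Furstenberg set} if there is a family of lines, of Hausdorff dimension at least $t$, each of which meets $E$ in a set of Hausdorff dimension at least $s$. In the plane, (\ref{eq:LS}) gives $\dim_H(E)\geq s+\min\{s,t\}$. Ren and Wang~\cite{RenWan23}, building on work of Orponen and Shmerkin~\cite{OrpShm21,OrpShm23}, have since proved the sharp planar bound
\[\dim_H(E)\geq s+\varphi_s(t)\,,\qquad\text{where}\quad\varphi_s(t)=\min\Big\{t,\,\frac{s+t}{2},\,1\Big\}\,.\]

Less is known for $n\geq3$, where $t$ ranges up to $2n-2$. H\'era, Keleti, and M\'ath\'e~\cite{HeKeMa19} proved the lower bound $2s-1+\min\{t,1\}$, and H\'era~\cite{Hera19} proved the lower bound $s+t/2$. Zahl~\cite{Zahl23} found the sharp bound for unions of full lines, confirming a conjecture of D. Oberlin. Gan~\cite{Gan25} showed that over prime fields the planar estimate implies sharp estimates in all dimensions, with exponents given by what he called the Furstenberg index. In Euclidean space, Cs\"ornyei and Stull~\cite{CsoStu26} and Nie~\cite{Nie26} recently established the corresponding bounds for families of \emph{hyperplanes}. To our knowledge, the problem for \emph{lines} has remained open in every dimension $n\geq3$.

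Our main theorem solves this problem in pointwise form. For $s\in(0,1]$ and $t>0$, write $t=2m+\tau$ with $m\in\{0,1,2,\ldots\}$ and $\tau\in(0,2]$, and let
\[\Phi(s,t)=m+\min\Big\{\tau,\,\frac{s+\tau}{2},\,1\Big\}\,.\]
Let $\Phi(s,0)=0$. The function $\Phi$ is continuous and nondecreasing in each argument.

\begin{thm}\label{thm:main}
For all $n\geq2$, $a,b\in\R^{n-1}$, and $x\in\R$ with $\dim^{a,b}(x)>0$,
\[\dim(x,ax+b)\geq\dim^{a,b}(x)+\Phi\big(\dim^{a,b}(x),\,\dim(a,b)\big)\,.\]
In particular, if $\dim(a,b)=2m+\tau$ as above, then almost every $x\in\R$ satisfies $\dim(x,ax+b)\geq1+m+\min\{\tau,1\}$.
\end{thm}

\noindent Inequality (\ref{eq:LS}) is trivial when $\dim^{a,b}(x)=0$, and otherwise it follows from Theorem~\ref{thm:main} because $\Phi(s,t)\geq\min\{s,t\}$. The latter inequality is strict whenever $s<\min\{t,1\}$ or $t>2$. The hypothesis $\dim^{a,b}(x)>0$ cannot be dropped, since a line with random slope may pass through the origin. For $n=2$, Theorem~\ref{thm:main} is a pointwise restatement of the theorem of Ren and Wang, which we use as an ingredient. The new content is the passage to $n\geq3$.

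In Theorem~\ref{thm:furstenberg} we deduce that the minimum Hausdorff dimension of an $(s,t)$-Furstenberg set in $\R^n$ is exactly
\[s+\Phi(s,t)=s+\frac t2+\frac12\min\{\tau,\,s,\,2-\tau\}\,.\]
This is the Euclidean counterpart of Gan's index for lines. It exceeds H\'era's bound unless $t$ is an even integer, and it reduces to Zahl's bound when $s=1$. For example, a $(1/2,3)$-Furstenberg set in $\R^3$ has dimension at least $9/4$, where H\'era's bound gives $2$. It also follows that Theorem~\ref{thm:main}, which holds relative to every oracle, is optimal (Corollary~\ref{cor:sharp}).

Section~\ref{sec:prelim} reviews the algorithmic background and introduces a notation that suppresses sublinear error terms. Section~\ref{sec:main} outlines and then gives the proof of the main theorem, and Section~\ref{sec:app} treats Furstenberg sets and sharpness. We close with some questions that remain. Routine proofs are collected in a technical appendix.

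\section{Algorithmic Information Preliminaries}\label{sec:prelim}

\subsection{Kolmogorov Complexity of Finite Data}

We write $K(u|w)$ for the prefix-free Kolmogorov complexity of $u$ given $w$, where $u$ and $w$ are strings or encoded tuples of rationals. Logarithms are base 2. We rely on two standard facts~\cite{LiVit08}, stated for data of length $O(r)$. The first is \emph{symmetry of information}:
\[K(u,v|w)=K(u|w)+K(v|u,w)+O(\log r)\,.\]

The second relates complexity to counting. At most $2^k$ strings $u$ satisfy $K(u|w)\leq k$, and an algorithm can list them given $k$ and $w$. Call a set $S$ \emph{enumerable given $w$} if its elements can be listed by an algorithm that receives $w$ and $O(\log r)$ further bits; the algorithm need not recognize when its list is complete. Every element $u$ of such a set satisfies
\begin{equation}\label{eq:enum}
K(u|w)\leq\log|S|+O(\log r)\,.
\end{equation}

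\subsection{Effective Dimension in Euclidean Spaces}

For $x\in\R^d$ and $r\in\N$, let $K_r(x)$ be the least value of $K(p)$ over rational points $p$ within distance $2^{-r}$ of $x$. For $y\in\R^{d'}$, let
\[K_{j,r}(x|y)=\max_q\min_pK(p|q)\,,\]
where $q$ ranges over rational points within $2^{-r}$ of $y$, and $p$ over rational points within $2^{-j}$ of $x$. We write $K_r(x|y)$ for $K_{r,r}(x|y)$. The \emph{dimension} of $x$ and its \emph{conditional dimension} given $y$ are
\[\dim(x)=\liminf_{r\to\infty}\frac{K_r(x)}{r}\qquad\text{and}\qquad\dim(x|y)=\liminf_{r\to\infty}\frac{K_r(x|y)}{r}\,.\]
A superscript, as in $K^A$ or $\dim^{A,y}$, gives the underlying machine oracle access to a set $A\subseteq\N$ or to the binary expansion of a point $y$. For any fixed oracle, almost every real number has dimension 1 relative to that oracle.

Let $x\uhr r=2^{-r}\lfloor2^rx\rfloor$, with the floor taken in each coordinate.

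\begin{lem}\label{lem:trunc}
\textup{(J. Lutz and N. Lutz~\cite{LutLut18}; N. Lutz and Stull~\cite{LutStu20})}
For fixed $x$ and $y$, and for all $j\leq r$,
\begin{align*}
K_r(x)&=K(x\uhr r)+O(\log r)\,,\\
K_{j,r}(x|y)&=K(x\uhr j\,|\,y\uhr r)+O(\log r)\,,\\
K^y_j(x)&\leq K_{j,r}(x|y)+O(\log r)\,.
\end{align*}
In particular, $\dim^y(x)\leq\dim(x|y)$.
\end{lem}

Every statement and proof in Sections~\ref{sec:prelim} and~\ref{sec:main} remains valid when all complexities are taken relative to one fixed oracle. We therefore omit that oracle from the proofs.

\subsection{Information Rates}

We will compare complexities at many precisions simultaneously, so it is convenient to take limits once, at the outset. Fix a nonprincipal ultrafilter $\U$ on $\N$. A statement holds for \emph{most} $r$ if the set of $r$ for which it holds belongs to $\U$.

An \emph{object} is a sequence $u=(u_r)_{r\in\N}$ in which $u_r$ is a piece of finite data of length $O(r)$. The \emph{information rate} of an object $u$ given an object $w$ is
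\[h(u|w)=\lim_{r\to\U}\frac{K(u_r|w_r)}{r}\,,\]
and $h(u)$ is its rate given the empty object. Conditioning never increases a rate, and symmetry of information becomes the exact \emph{chain rule}
\[h(u,v|w)=h(u|w)+h(v|u,w)\,.\]
We say that $u$ \emph{determines} $v$ if $h(v|u)=0$. In that case the chain rule gives $h(v|w)\leq h(u|w)$ and $h(w'|u,w)\leq h(w'|v,w)$ for all objects $w$ and $w'$. We use these rules without comment.

A \emph{vector} in $\R^d$ is a bounded sequence $X=(X_r)_{r\in\N}$ of points in $\R^d$, and we identify a point with the corresponding constant vector. For $\gamma\in[0,1]$, define the object
\[X[\gamma]=\big(X_r\uhr\lfloor\gamma r\rfloor\big)_{r\in\N}\,.\]

Let $\Theta_r=2^{-r}\Z\cap[0,1)$. An object $\theta$ with $\theta_r\in\Theta_r^k$ is \emph{random given $w$} if $h(\theta|w)=k$. By counting, such a $\theta$ exists for every $k$ and $w$.

\begin{lem}\label{lem:rates}
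Let $X$ be a vector in $\R^d$, let $w$ be an object, and let $0\leq\alpha\leq\beta\leq1$.
\begin{itemize}
\item[\textup{(i)}] $X[\beta]$ determines $X[\alpha]$, and $h(X[\beta]\,|\,X[\alpha],w)\leq d(\beta-\alpha)$. Also, $h(X[0])=0$.
\item[\textup{(ii)}] Suppose $Y_r=f_r(X_r)$, where the $f_r$ are polynomial maps of bounded degree with bounded rational coefficients that are computable from $w_r$. Then $(X[\beta],w)$ determines $Y[\beta]$.
\item[\textup{(iii)}] The limit defining $h(X[\beta]\,|\,X[\gamma],w)$ is uniform in $\gamma\in[0,\beta]$.
\item[\textup{(iv)}] Suppose $\theta$ is random given $w$. Then any tuple of entries of $\theta$ is random given $w$ and the remaining entries. If $w$ determines $u$ and $v$, then $h(u|v,\theta)=h(u|v)$.
\end{itemize}
\end{lem}

The next lemma discards surplus information from a vector. It is the oracle construction of Lutz and Stull~\cite{LutStu20}, expressed in terms of rates. Lemmas~\ref{lem:rates} and~\ref{lem:lower} are both proved in the appendix.

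\begin{lem}\label{lem:lower}
Let $X$ be a vector and $0\leq t\leq h(X[1])$. There is an object $D$, determined by $X[1]$, such that $h(X[\gamma]\,|\,D)=\min\{h(X[\gamma]),t\}$ for every $\gamma\in[0,1]$.
\end{lem}

\section{Bounding the Dimension of $(x,ax+b)$ in $\R^n$}\label{sec:main}

We will prove Theorem~\ref{thm:main} in the following stronger form, in which the first term of the bound is a conditional dimension and an arbitrary oracle is allowed.\footnote{Lutz and Stull also state a variant of (\ref{eq:LS}) in which the oracle $A$ is left out of the term $\dim^{a,b}(x)$. We neither use nor extend that variant. Here every term is relative to $A$.}

{\renewcommand{\thethm}{\ref{thm:main}}
\begin{thm}\textup{(Restated)}
Let $n\geq2$, $a,b\in\R^{n-1}$, $x\in\R$, and $A\subseteq\N$. Let $s=\dim^{A,a,b}(x)$ and $t=\dim^A(a,b)$. If $s>0$, then
\[\liminf_{r\to\infty}\frac{K^A_r(x,ax+b)-K^A_r(x|a,b)}{r}\geq\Phi(s,t)\,,\]
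and hence $\dim^A(x,ax+b)\geq\dim^A(x|a,b)+\Phi(s,t)$.
\end{thm}
\addtocounter{thm}{-1}}

We begin with an informal outline. The task is to show that the point carries information about the line at rate at least $\Phi(s,t)$. A line in $\R^n$ is a list of $n-1$ planar lines $(a_i,b_i)$. Imagine revealing them one at a time, with the $i$\textsuperscript{th} contributing new information at rate $c_i\in[0,2]$, where $\sum c_i=t$. If the planar theorem applied at each step, the point would account for at least $\sum\varphi_s(c_i)$ of this information, and the concavity of $\varphi_s$ would give $\Phi(s,t)$. This is the reason to expect, as Gan~\cite{Gan25} proved over prime fields, that the planar case governs all others.

In Euclidean space this argument fails. The planar theorem requires information to be present at all coarser precisions, and the fine digits of one planar line may give away the coarse digits of another. We therefore interleave the digits of the planar lines. Each step, called a \emph{move}, raises the precision of just one of them. Two kinds of moves are useful:
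\begin{itemize}
\item[(i)] those in which every initial portion reveals information at rate at least $\tau$;
\item[(ii)] those in which every final portion reveals information at rate at most $\tau$.
\end{itemize}
Section~\ref{ssec:planar} puts the planar theorem into the form we need, and Section~\ref{ssec:shear} proves two estimates for random shears. In Section~\ref{ssec:moves} we measure the gain from a single move. The key step is in Section~\ref{ssec:finding}: after a random shear, a move of kind (i) is always available when $\tau\leq1$, and a move of kind (ii) is always available when $\tau>1$. An extremal argument in Section~\ref{ssec:main} then completes the proof.

\subsection{The Information in a Point about a Planar Line}\label{ssec:planar}

Let $\delta$ be a negative power of 2. A nonempty finite set $S\subseteq\delta\Z^d$ is a \emph{$(\delta,s,C)$-set} if every dyadic cube of side $2^{-j}\in[\delta,1]$ contains at most $C2^{-sj}|S|$ points of $S$.

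\begin{thm}\label{thm:RW}
\textup{(Ren and Wang~\cite[Theorem 4.1]{RenWan23})}
For all $s\in(0,1]$, $c\in(0,2]$, and $\ve>0$, there is an $\eta_0>0$ such that the following holds for all sufficiently small $\delta$ and all $M\geq1$. Let $P\subseteq[0,1)^2$ be a $(\delta,c,\delta^{-\eta_0})$-set, and for each $p=(p_1,p_2)\in P$, let $T(p)\subseteq[0,1)$ be a $(\delta,s,\delta^{-\eta_0})$-set with $M$ elements. Then the set
\[\{(y,\,p_1y+p_2):p\in P,\ y\in T(p)\}\]
meets at least $\delta^{-\varphi_s(c)+\ve}M$ dyadic squares of side $\delta$.
\end{thm}

Ren and Wang state this in terms of tubes. To obtain the form above, assign to $(p,y)$ the dyadic tube dual to the square containing $(-y,p_1y+p_2)$; this tube passes through $p$. Constant factors are absorbed by adjusting $\ve$ and $\eta_0$.

To apply Theorem~\ref{thm:RW} to a single point, we enumerate all configurations that obey the same upper bounds on complexity. This way of producing $(\delta,s,C)$-sets is used by Cs\"ornyei and Stull~\cite{CsoStu26}.

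\begin{lem}\label{lem:planar}
Let $\lambda=(\lambda^1,\lambda^2)$ be a vector with values in $[0,1)^2$, let $x\in[0,1)$, and let $w$ be an object. Let $L,s\in(0,1]$ and $c\in[0,2]$, and suppose that for all $\gamma\in[0,L]$,
\[h(\lambda[\gamma]\,|\,w)\geq c\gamma\qquad\text{and}\qquad h(x[\gamma]\,|\,\lambda[L],w)\geq s\gamma\,.\]
Then the vector $\zeta=(x,\lambda^1x+\lambda^2)$ satisfies
\[h(\lambda[L]\,|\,\zeta[L],w)\leq h(\lambda[L]\,|\,w)-\varphi_s(c)L\,.\]
\end{lem}
\begin{proof}
The case $c=0$ is trivial, so by continuity we may assume that $c$ and $s$ are positive rationals. Let $\ve>0$, take $\eta_0$ from Theorem~\ref{thm:RW}, and fix a positive rational $\eta\leq\min\{\ve,\eta_0/2\}$. Put $R=\lfloor Lr\rfloor$, $\delta=2^{-R}$, $\bar\lambda=\lambda_r\uhr R$, and $\bar x=x\uhr R$. Let
\[k_1=K(\bar\lambda|w_r)\,,\quad k_2=K(\bar x|\bar\lambda,w_r)\,,\quad k_3=K\big(\bar x,(\bar\lambda^1\bar x+\bar\lambda^2)\uhr R\,\big|\,w_r\big)\,.\]
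By the hypotheses, the chain rule, and Lemma~\ref{lem:rates}(iii), for most $r$ the choice $(p,y)=(\bar\lambda,\bar x)$ satisfies
\begin{align}
K(p\,|\,p\uhr j,w_r)&\leq k_1-cj+\eta R\quad\text{for all }0\leq j\leq R\,,\label{eq:p}\\
K(y\,|\,y\uhr j,p,w_r)&\leq k_2-sj+\eta R\quad\text{for all }0\leq j\leq R\,,\label{eq:y}\\
K\big(y,(p_1y+p_2)\uhr R\,\big|\,w_r\big)&\leq k_3\,.\label{eq:py}
\end{align}

For $p\in\Theta_R^2$, let $S(p)$ be the set of $y\in\Theta_R$ that satisfy (\ref{eq:y}) and (\ref{eq:py}). This set is enumerable given $(p,w_r)$, and $\bar x\in S(\bar\lambda)$. By (\ref{eq:enum}), then, $|S(\bar\lambda)|\geq M:=\lceil2^{k_2-\eta R}\rceil$ for most $r$. Let $P$ be the set of $p\in\Theta_R^2$ that satisfy (\ref{eq:p}) and $|S(p)|\geq M$. This set is enumerable given $w_r$ and contains $\bar\lambda$, so $|P|\geq2^{k_1-\eta R}$ for most $r$.

By (\ref{eq:p}), a dyadic square of side $2^{-j}$ contains at most
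\[2^{k_1-cj+\eta R}\leq\delta^{-2\eta}2^{-cj}|P|\]
points of $P$, so $P$ is a $(\delta,c,\delta^{-2\eta})$-set. In the same way, (\ref{eq:y}) shows that every $M$-element subset $T(p)$ of $S(p)$ is a $(\delta,s,\delta^{-2\eta})$-set. Theorem~\ref{thm:RW} now provides at least $\delta^{-\varphi_s(c)+\ve}M$ distinct pairs $(y,(p_1y+p_2)\uhr R)$ that satisfy (\ref{eq:py}). Hence
\[k_3\geq k_2+(\varphi_s(c)-2\ve)R\,.\]

The pair in the definition of $k_3$ is within $O(\delta)$ of $\zeta_r\uhr R$. Dividing by $r$, taking the limit, and letting $\ve\to0$, we obtain
\[h(\zeta[L]\,|\,w)\geq h(x[L]\,|\,\lambda[L],w)+\varphi_s(c)L=h(\zeta[L]\,|\,\lambda[L],w)+\varphi_s(c)L\,.\]
By the chain rule, this is equivalent to the conclusion.
\end{proof}

\subsection{Two Estimates for Random Shears}\label{ssec:shear}

For $\vartheta\in\R^k$, $\xi=(\xi^1,\ldots,\xi^k)\in(\R^2)^k$, and $v\in\R^2$, write
\[\vartheta\cdot\xi=\sum_i\vartheta^i\xi^i\in\R^2\qquad\text{and}\qquad\vartheta\otimes v=(\vartheta^1v,\ldots,\vartheta^kv)\in(\R^2)^k\,.\]
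Both estimates in this section rest on the following fact, which is verified in the appendix.

\begin{obs}\label{obs:trans}
Let $k\geq1$, let $(\xi,\zeta)\in(\R^2)^k\times\R^2$ be nonzero, and let $\omega>0$. The fraction of $\vartheta\in\Theta_r^k$ with $|\zeta+\vartheta\cdot\xi|\leq\omega$ is $O_k\big(\omega/|(\xi,\zeta)|+2^{-r}\big)$.
\end{obs}

The first estimate says that a random combination of planar lines captures all of their joint information up to some precision, and gains information at average rate at least 1 thereafter. Its proof is Kaufman's counting argument for Marstrand's projection theorem~\cite{Kauf68}. Related algorithmic statements appear in~\cite{LutStu24,CsoStu26}.

\begin{lem}\label{lem:project}
Let $k\geq0$, let $X=(u,v)$ be a vector in $\R^2\times(\R^2)^k$, and let $w$ be an object. Let $\theta$, with $\theta_r\in\Theta_r^k$, be random given $(X[1],w)$, and let $Y=u+\theta\cdot v$. For every $\rho\in[0,1]$ there is a $\gamma\in[0,\rho]$ such that
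\[h(Y[\rho]\,|\,w,\theta)\geq h(X[\gamma]\,|\,w)+\rho-\gamma\,.\]
\end{lem}
\begin{proof}
If $k=0$, take $\gamma=\rho$. Assume $k\geq1$, and let
\[E=\max_{\gamma\in[0,\rho]}\big\{h(X[\rho]\,|\,X[\gamma],w)-(\rho-\gamma)\big\}\geq0\,.\]
The maximum is attained, by Lemma~\ref{lem:rates}(i). It suffices to show that
\begin{equation}\label{eq:fiber}
h(X[\rho]\,|\,Y[\rho],w,\theta)\leq E\,.
\end{equation}
Indeed, $h(X[\rho]\,|\,w,\theta)=h(X[\rho]\,|\,w)$ by Lemma~\ref{lem:rates}(iv), so (\ref{eq:fiber}) gives $h(Y[\rho]\,|\,w,\theta)\geq h(X[\rho]\,|\,w)-E$. This is the conclusion for a maximizing $\gamma$.

Fix rationals $e>E$ and $\eta>0$, a large integer $C$, and an integer box containing all truncations of all the points $X_r$. Put $R=\lfloor\rho r\rfloor$ and $\bar X=X_r\uhr R$. Let $S$ be the set of points $V\in2^{-R}\Z^{2k+2}$ in the box such that
\[K(V\,|\,V\uhr j,w_r)\leq er+R-j\quad\text{for all }0\leq j\leq R\,.\]
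This set is enumerable given $w_r$, and by Lemma~\ref{lem:rates}(iii) it contains $\bar X$ for most $r$. A dyadic cube of side $2^{-j}$ contains at most $2^{er+R-j}$ points of $S$.

For $\vartheta\in\Theta_r^k$, let $\pi_\vartheta(u',v')=u'+\vartheta\cdot v'$, and let $\mu(\vartheta)$ be the number of $V\in S$ with $|\pi_\vartheta(V-\bar X)|\leq2C2^{-R}$. Sort the points of $S\setminus\{\bar X\}$ into classes $j=0,\ldots,R$ in which $|V-\bar X|$ is comparable to $2^{-j}$. Class $j$ has $O(2^{er+R-j})$ points. By Observation~\ref{obs:trans}, each of them is counted in $\mu(\vartheta)$ for an $O(2^{j-R})$ fraction of the $\vartheta$. The mean of $\mu$ is therefore $O(r2^{er})$.

It follows that $\{\vartheta:\mu(\vartheta)>2^{(e+\eta)r}\}$ has $O(r2^{kr-\eta r})$ elements. This set is enumerable given $(\bar X,w_r)$. Since $\theta$ is random given $(X[1],w)$, inequality (\ref{eq:enum}) implies that $\mu(\theta_r)\leq2^{(e+\eta)r}$ for most $r$.

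Given $Y_r\uhr R$, $w_r$, and $\theta_r$, we can enumerate the points $V\in S$ such that $|\pi_{\theta_r}(V)-Y_r\uhr R|\leq C2^{-R}$. If $C$ is large enough, then $\bar X$ is among them, and so there are at most $\mu(\theta_r)$ of them. Thus the left side of (\ref{eq:fiber}) is at most $e+\eta$. Let $e\to E$ and $\eta\to0$.
\end{proof}

The second estimate is dual to the first. It bounds from above the information that remains in one planar line after it has been mixed randomly into $k$ others and those $k$ have been revealed. The count takes place in frequency space, as in the $L^2$ arguments of Falconer~\cite{Falc82} and D. Oberlin~\cite{Ober14}.

\begin{lem}\label{lem:slice}
Let $k\geq0$, let $X=(u,v)$ be a vector in $(\R^2)^k\times\R^2$, and let $w$ be an object. Let $\theta$, with $\theta_r\in\Theta_r^k$, be random given $(X[1],w)$, and let $Y=u+\theta\otimes v$. For every $\rho\in[0,1]$ there is a $\gamma\in[\rho,1]$ such that
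\[h(v[1]\,|\,v[\rho],Y[1],w,\theta)\leq h(X[1]\,|\,X[\gamma],w)-2k(1-\gamma)+(\gamma-\rho)\,.\]
\end{lem}
\begin{proof}
If $k=0$, take $\gamma=\rho$. Assume $k\geq1$, and let $E$ be the maximum of the right side over $\gamma\in[\rho,1]$. Fix rationals $e>E$ and $\eta>0$ and a large integer $C$. Put $R=\lfloor\rho r\rfloor$, $\bar X=X_r\uhr r$, and $\kappa=K(\bar X|w_r)$. Let $S$ be the set of $V\in2^{-r}\Z^{2k+2}$ such that $K(V|w_r)\leq\kappa$ and
\[K(V\,|\,V\uhr j,w_r)\leq B_j:=er+2k(r-j)-(j-R)\quad\text{for all }R\leq j\leq r\,.\]
This set is enumerable given $w_r$, it has at most $2^\kappa$ elements, and by Lemma~\ref{lem:rates}(iii) it contains $\bar X$ for most $r$. For $R\leq j\leq r$, a dyadic cube of side $2^{-j}$ contains at most $2^{B_j}$ points of $S$.

For $V\in S$ and $\vartheta\in\Theta_r^k$, let $\mu(V,\vartheta)$ be the number of $V'\in S$ for which the difference $(u',v')=V'-V$ satisfies
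\[|u'+\vartheta\otimes v'|\leq2C2^{-r}\qquad\text{and}\qquad|v'|\leq2C2^{-R}\,.\]
We claim that
\begin{equation}\label{eq:L2}
2^{-kr}\sum_{\vartheta\in\Theta_r^k}\sum_{V\in S}\mu(V,\vartheta)=O\big(r2^{er}|S|\big)\,.
\end{equation}

To prove this, fix a nonnegative Schwartz function $\chi$ on $(\R^2)^k\times\R^2$ that is at least 1 on the ball of radius $4C$ and whose Fourier transform is supported in the unit ball. Let $\chi_\vartheta(u',v')=\chi(2^r(u'+\vartheta\otimes v'),\,2^Rv')$. A change of variables gives
\[\widehat{\chi_\vartheta}(\xi,\zeta)=2^{-2kr-2R}\,\widehat\chi\big(2^{-r}\xi,\,2^{-R}(\zeta-\vartheta\cdot\xi)\big)\,.\]
Write $\Xi=(\xi,\zeta)$ and $f(\Xi)=\big|\sum_{V\in S}\exp(2\pi i\,V\cdot\Xi)\big|^2$. By Fourier inversion,
\[\sum_{V\in S}\mu(V,\vartheta)\leq\sum_{V,V'\in S}\chi_\vartheta(V'-V)\leq\int f(\Xi)\,|\widehat{\chi_\vartheta}(\Xi)|\,d\Xi\,.\]
If $\widehat{\chi_\vartheta}(\Xi)\neq0$, then $|\xi|\leq2^r$ and $|\zeta-\vartheta\cdot\xi|\leq2^R$, so $|\Xi|\leq C'2^r$ for a constant $C'$. For such a $\Xi$, Observation~\ref{obs:trans} shows that $|\zeta-\vartheta\cdot\xi|\leq2^R$ for only an $O(\min\{1,2^R/|\Xi|\})$ fraction of the $\vartheta$. Up to a constant factor, the left side of (\ref{eq:L2}) is therefore at most
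\begin{equation}\label{eq:annuli}
2^{-2kr-2R}\sum_{j=R}^r2^{R-j}\int_{|\Xi|\leq C'2^j}f(\Xi)\,d\Xi\,.
\end{equation}
The $j$\textsuperscript{th} integral is at most a constant times
\begin{align*}
\int f(\Xi)\exp(-\pi4^{-j}|\Xi|^2)\,d\Xi&=2^{(2k+2)j}\sum_{V,V'\in S}\exp(-\pi4^j|V-V'|^2)\\
&=O\big(2^{(2k+2)j+B_j}|S|\big)\,,
\end{align*}
where the last step groups the points $V'$ by dyadic cubes of side $2^{-j}$. Since
\[-2kr-2R+(R-j)+(2k+2)j+B_j=er\,,\]
each term of (\ref{eq:annuli}) is $O(2^{er}|S|)$. This proves (\ref{eq:L2}).

By (\ref{eq:L2}), the set of pairs $(V,\vartheta)$ with $\mu(V,\vartheta)>2^{(e+\eta)r}$ has $O(r2^{\kappa+kr-\eta r})$ elements, and it is enumerable given $w_r$. On the other hand, $h(X[1],\theta\,|\,w)=h(X[1]\,|\,w)+k$. So (\ref{eq:enum}) implies that $\mu(\bar X,\theta_r)\leq2^{(e+\eta)r}$ for most $r$.

Given $v_r\uhr R$, $Y_r\uhr r$, $w_r$, and $\theta_r$, we can enumerate the points $(u',v')\in S$ with
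\[|u'+\theta_r\otimes v'-Y_r\uhr r|\leq C2^{-r}\qquad\text{and}\qquad|v'-v_r\uhr R|\leq C2^{-R}\,.\]
If $C$ is large enough, then $\bar X$ is among them, and so there are at most $\mu(\bar X,\theta_r)$ of them. Hence $h(X[1]\,|\,v[\rho],Y[1],w,\theta)\leq e+\eta$. Since $X[1]$ determines $v[1]$, the lemma follows by letting $e\to E$ and $\eta\to0$.
\end{proof}

\subsection{The Gain from a Single Move}\label{ssec:moves}

We now fix notation for the rest of Section~\ref{sec:main}. Let $N=n-1$, $a,b\in\R^N$, and $x\in[0,1)$. Assume that $s=\dim^{a,b}(x)$ and $t=\dim(a,b)$ are positive, and write $t=2m+\tau$ with $\tau\in(0,2]$. Since $t\leq2N$, we have $m+1\leq N$. Let $\Lambda^i=(a_i,b_i)$ and $\Lambda=(\Lambda^1,\ldots,\Lambda^N)$. By Lemma~\ref{lem:trunc}, for all $\gamma\in[0,1]$,
\[h(\Lambda[\gamma])\geq t\gamma\qquad\text{and}\qquad h(x[\gamma]\,|\,\Lambda[1])\geq s\gamma\,.\]
Let $D$ be the object given by Lemma~\ref{lem:lower} for $\Lambda$ and $t$.

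Next we apply a random shear. Put
\[\nu=\begin{cases}m+1&\text{if }\tau\leq1\,,\\m&\text{if }\tau>1\,,\end{cases}\]
and let $\theta=(\theta^{ji})_{1\leq j\leq\nu<i\leq N}$ be a matrix that is random given $(\Lambda[1],x[1])$. The matrix is empty if $\nu$ is $0$ or $N$. Define vectors $\ell^1,\ldots,\ell^N$ in $\R^2$ by
\[\ell^j=\Lambda^j+\sum_{i>\nu}\theta^{ji}\Lambda^i\quad(j\leq\nu)\,,\qquad\ell^i=\Lambda^i\quad(i>\nu)\,.\]
Let $\ell=(\ell^1,\ldots,\ell^N)$, and let $z=(x,y^1,\ldots,y^N)$, where $y^i=\ell^i_1x+\ell^i_2$. Given $\theta$, the objects $\ell[\gamma]$ and $\Lambda[\gamma]$ determine each other by Lemma~\ref{lem:rates}(ii), and so do $z[1]$ and $(x,ax+b)[1]$.

Write $H(u|v)$ for $h(u|v,D,\theta)$. Whenever we work with $H$, the word ``determines'' is understood with $D$ and $\theta$ given. Lemmas~\ref{lem:rates}(iv) and~\ref{lem:lower} yield, for all $\gamma\in[0,1]$,
\begin{gather}
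H(\ell[\gamma])\geq t\gamma\,,\qquad H(\ell[1])=t\,,\label{eq:line}\\
H(x[\gamma]\,|\,\ell[1])=h(x[\gamma]\,|\,\Lambda[1])\geq s\gamma\,.\label{eq:position}
\end{gather}

A \emph{state} is a point $p\in[0,1]^N$, which assigns a precision to each planar line. Let $\|p\|_1=\sum_ip_i$, $\one=(1,\ldots,1)$, and $\ell[p]=(\ell^1[p_1],\ldots,\ell^N[p_N])$. Define
\[G(p)=H(\ell[p])\qquad\text{and}\qquad J(p)=G(p)-2H(\ell[p]\,|\,z[1])\,.\]
By Lemma~\ref{lem:rates}(i), both functions are Lipschitz and vanish at $0$. The information that $z$ carries about $\ell[p]$ has rate $(G(p)+J(p))/2$, so $J$ measures how far this exceeds half of the total. The corresponding planar quantity is the concave function
\[\psi(c)=2\varphi_s(c)-c=\min\{c,\,s,\,2-c\}\,,\qquad c\in[0,2]\,.\]
Our goal is to show that $J(\one)\geq\psi(\tau)$.

A \emph{move} goes from a state $p$ to a state $q=p+Le_i$, where $L>0$ and $e_i$ is a standard basis vector. Its \emph{profile} is the function $F(\gamma)=G(p+\gamma e_i)-G(p)$ on $[0,L]$, which is nondecreasing and $2$-Lipschitz. The move is \emph{fast} if $F(\gamma)\geq\tau\gamma$ for all $\gamma$, and it is \emph{slow} if $F(L)-F(\gamma)\leq\tau(L-\gamma)$ for all $\gamma$.

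To bound the gain from a move, we cut its profile along supporting lines. Decompositions of this type are a standard tool in multiscale arguments; see~\cite{KelShm19,OrpShm21,RenWan23}.

\begin{lem}\label{lem:move}
Consider a move from $p$ to $q=p+Le_i$, with profile $F$.
\begin{itemize}
\item[\textup{(i)}] $J(q)\geq J(p)$.
\item[\textup{(ii)}] If the move is fast and $\tau<2$, then $\displaystyle J(q)-J(p)\geq\frac{\psi(\tau)}{2-\tau}\big(2L-F(L)\big)$.
\item[\textup{(iii)}] If the move is slow, then $\displaystyle J(q)-J(p)\geq\frac{\psi(\tau)}{\tau}F(L)$.
\end{itemize}
\end{lem}
\begin{proof}
We first show that, for every $c\in[0,2]$,
\begin{equation}\label{eq:basic}
\text{if }F(\gamma)\geq c\gamma\text{ on }[0,L]\text{, then }J(q)-J(p)\geq(c+\psi(c))L-F(L)\,.
\end{equation}
Let $w=(\ell[p],D,\theta)$ and $R=\lfloor p_ir\rfloor$, and let
\[\lambda_r=2^R\big(\ell^i_r-\ell^i_r\uhr R\big)\in[0,1)^2\,.\]
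Given $w$, the objects $\lambda[\gamma]$ and $\ell^i[p_i+\gamma]$ determine each other, so $h(\lambda[\gamma]\,|\,w)=F(\gamma)$. By (\ref{eq:position}), we also have $h(x[\gamma]\,|\,\lambda[L],w)\geq H(x[\gamma]\,|\,\ell[1])\geq s\gamma$. Thus Lemma~\ref{lem:planar} applies to $\zeta=(x,\lambda^1x+\lambda^2)$. Now
\[\lambda_r^1x+\lambda_r^2=2^R\big(y^i_r-(\ell^i_{1,r}\uhr R)\,x-\ell^i_{2,r}\uhr R\big)\]
and $R+\lfloor Lr\rfloor\leq r$, so $(z[1],w)$ determines $\zeta[L]$. Therefore
\[H(\ell[q]\,|\,z[1])-H(\ell[p]\,|\,z[1])=h(\lambda[L]\,|\,z[1],w)\leq F(L)-\varphi_s(c)L\,,\]
and (\ref{eq:basic}) follows from the definition of $J$.

Now suppose that $0\leq c_0<c_1\leq2$ and that, for all $\gamma\in[0,L]$,
\begin{equation}\label{eq:slopes}
F(\gamma)\geq c_0\gamma\qquad\text{and}\qquad F(L)-F(\gamma)\leq c_1(L-\gamma)\,.
\end{equation}
Let $\bar\psi$ be the affine function that agrees with $\psi$ at $c_0$ and $c_1$. By concavity, $\psi\geq\bar\psi$ on $[c_0,c_1]$. Let $\ve>0$, and choose $c_0=d_0<d_1<\cdots<d_k=c_1$ with gaps at most $\ve$. For each $j$, let $\gamma_j$ minimize $F(\gamma)-d_j\gamma$ on $[0,L]$. By (\ref{eq:slopes}), we may take $\gamma_0=0$ and $\gamma_k=L$. With $L_j=\gamma_{j+1}-\gamma_j$, minimality gives
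\begin{equation}\label{eq:pieces}
d_jL_j\leq F(\gamma_{j+1})-F(\gamma_j)\leq d_{j+1}L_j\,,
\end{equation}
which in particular forces $L_j\geq0$. Minimality also gives $F(\gamma)-F(\gamma_j)\geq d_j(\gamma-\gamma_j)$ for all $\gamma$. So whenever $L_j>0$, we may apply (\ref{eq:basic}) with $c=d_j$ to the move from $p+\gamma_je_i$ to $p+\gamma_{j+1}e_i$. By (\ref{eq:pieces}), this move increases $J$ by at least $(\psi(d_j)-\ve)L_j$. Summing over $j$,
\[J(q)-J(p)\geq\sum_j\bar\psi(d_j)L_j-\ve L=L\,\bar\psi\Big(\frac1L\sum_jd_jL_j\Big)-\ve L\,.\]
By (\ref{eq:pieces}) again, $\sum_jd_jL_j$ is within $\ve L$ of $F(L)$. Letting $\ve\to0$, we obtain
\[J(q)-J(p)\geq L\,\bar\psi\big(F(L)/L\big)\,.\]
Since $\psi(0)=\psi(2)=0$, statements (i), (ii), and (iii) are the cases in which $(c_0,c_1)$ is $(0,2)$, $(\tau,2)$, and $(0,\tau)$, respectively.
\end{proof}

\subsection{Finding Fast and Slow Moves}\label{ssec:finding}

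When $\tau\leq1$, we work backward from a given state by lowering its highest precision. This uses the randomness of a row of $\theta$.

\begin{lem}\label{lem:fast}
Suppose $\tau\leq1$, and let $\Omega=[0,1]^{m+1}\times\{0\}^{N-m-1}$. For every nonzero $p\in\Omega$, there is a fast move from some state in $\Omega$ to $p$.
\end{lem}
\begin{proof}
Choose $j\leq m+1$ so that $\rho=p_j>0$ is the largest entry of $p$. Let $W$ be the tuple of the $m$ objects $\ell^{j'}[p_{j'}]$ with $j'\leq m+1$ and $j'\neq j$, and let
\[f(\gamma)=H(\ell^j[\gamma]\,|\,W)\,.\]
Up to an additive constant, $f(\gamma)$ is the value of $G$ at the state obtained from $p$ by changing $p_j$ to $\gamma$. It suffices to show that
\begin{equation}\label{eq:fast}
f(\rho)-f(\gamma)\geq\tau(\rho-\gamma)\quad\text{for some }\gamma\in[0,\rho)\,.
\end{equation}
For then the minimum of $f(\gamma)-\tau\gamma$ on $[0,\rho]$ is attained at some $\gamma^*<\rho$, and the move that raises the $j$\textsuperscript{th} entry from $\gamma^*$ to $\rho$ is fast.

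Let $X=(\Lambda^j,\Lambda^{m+2},\ldots,\Lambda^N)$. Let $w$ consist of $W$, $D$, and all rows of $\theta$ other than row $j$. Both $X[1]$ and $w$ are determined by $\Lambda[1]$ and those other rows. By Lemma~\ref{lem:rates}(iv), row $j$ is therefore random given $(X[1],w)$, and $h(X[\gamma]\,|\,w)=H(X[\gamma]\,|\,W)$ for all $\gamma$. Lemma~\ref{lem:project}, applied with $Y=\ell^j$, gives a $\gamma\in[0,\rho]$ such that
\begin{equation}\label{eq:useproject}
f(\rho)\geq H(X[\gamma]\,|\,W)+\rho-\gamma\,.
\end{equation}

Suppose first that $\gamma<\rho$. Since $X[\gamma]$ determines $\ell^j[\gamma]$, inequality (\ref{eq:useproject}) gives $f(\rho)-f(\gamma)\geq\rho-\gamma$. As $\tau\leq1$, this proves (\ref{eq:fast}).

Suppose instead that $\gamma=\rho$. Let $W'$ be the tuple of the $m$ objects $\ell^{j'}[\rho]$ with $j'\leq m+1$ and $j'\neq j$. Then $W'$ determines $W$, because $\rho$ is the largest entry of $p$, and $(W',X[\rho])$ determines $\ell[\rho]$. By (\ref{eq:line}) and (\ref{eq:useproject}),
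\[t\rho\leq H(W')+H(X[\rho]\,|\,W')\leq2m\rho+H(X[\rho]\,|\,W)\leq2m\rho+f(\rho)\,.\]
Thus $f(\rho)-f(0)=f(\rho)\geq\tau\rho$, which again proves (\ref{eq:fast}).
\end{proof}

When $\tau>1$, we work forward by raising the lowest precision. This uses the randomness of a column of $\theta$.

\begin{lem}\label{lem:slow}
Suppose $\tau>1$, and let $\Omega=\{1\}^m\times[0,1]^{N-m}$. For every $p\in\Omega$ other than $\one$, there is a slow move from $p$ to some state in $\Omega$.
\end{lem}
\begin{proof}
Choose $i>m$ so that $\rho=p_i<1$ is the smallest entry of $p$. Let $W$ be the tuple of the objects $\ell^{i'}[p_{i'}]$ with $i'>m$ and $i'\neq i$. Let $Y=(\ell^1,\ldots,\ell^m)$ and $v=\ell^i=\Lambda^i$, and let
\[f(\gamma)=H(v[\gamma]\,|\,Y[1],W)\,.\]
Up to an additive constant, $f(\gamma)$ is the value of $G$ at the state obtained from $p$ by changing $p_i$ to $\gamma$. It suffices to show that
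\begin{equation}\label{eq:slow}
f(\gamma)-f(\rho)\leq\tau(\gamma-\rho)\quad\text{for some }\gamma\in(\rho,1]\,.
\end{equation}
For then the minimum of $f(\gamma)-\tau\gamma$ on $[\rho,1]$ is attained at some $\gamma^*>\rho$, and the move that raises the $i$\textsuperscript{th} entry from $\rho$ to $\gamma^*$ is slow.

Let $\vartheta=(\theta^{1i},\ldots,\theta^{mi})$ be column $i$ of $\theta$, and define $u=(u^1,\ldots,u^m)$ by
\[u^j=\Lambda^j+\sum_{i'>m,\ i'\neq i}\theta^{ji'}\Lambda^{i'}\,,\]
so that $Y=u+\vartheta\otimes v$. Let $X=(u,v)$, and let $w$ consist of $W$, $D$, and all other columns of $\theta$. Both $X[1]$ and $w$ are determined by $\Lambda[1]$ and those other columns. By Lemma~\ref{lem:rates}(iv), $\vartheta$ is therefore random given $(X[1],w)$, and $h(X[1]\,|\,X[\gamma],w)=H(X[1]\,|\,X[\gamma],W)$ for all $\gamma$. Lemma~\ref{lem:slice} gives a $\gamma\in[\rho,1]$ such that
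\begin{equation}\label{eq:useslice}
f(1)-f(\rho)\leq H(X[1]\,|\,X[\gamma],W)-2m(1-\gamma)+(\gamma-\rho)\,.
\end{equation}
Notice that, given $\theta$, the objects $X[\beta]$ and $(Y[\beta],v[\beta])$ determine each other for every $\beta\in[0,1]$.

Suppose first that $\gamma>\rho$. By the chain rule,
\begin{align*}
H(X[1]\,|\,X[\gamma],W)&\leq H(Y[1]\,|\,Y[\gamma])+H(v[1]\,|\,v[\gamma],Y[1],W)\\
&\leq2m(1-\gamma)+f(1)-f(\gamma)\,.
\end{align*}
Substituting this into (\ref{eq:useslice}) gives $f(\gamma)-f(\rho)\leq\gamma-\rho$. As $\tau>1$, this proves (\ref{eq:slow}).

Suppose instead that $\gamma=\rho$. Because $\rho$ is the smallest entry of $p$, the pair $(X[\rho],W)$ determines $\ell[\rho]$. Also, $\ell[1]$ determines $X[1]$. By (\ref{eq:line}),
\[H(X[1]\,|\,X[\rho],W)\leq H(\ell[1]\,|\,\ell[\rho])\leq t(1-\rho)\,.\]
Now (\ref{eq:useslice}) gives $f(1)-f(\rho)\leq\tau(1-\rho)$, which again proves (\ref{eq:slow}).
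\end{proof}

\subsection{Proof of Main Theorem}\label{ssec:main}

A sequence of moves supplied by these lemmas need not terminate. We avoid constructing one by considering an extremal state.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We suppress the oracle $A$. If $t=0$, then the claim follows from $K_r(x,ax+b)\geq K_r(x|a,b)-O(\log r)$, so assume $t>0$. Replacing $x$ by $x-\lfloor x\rfloor$ and $b$ by $b+\lfloor x\rfloor a$ leaves $s$ and $t$ unchanged and alters the complexities in the statement by $O(\log r)$. We may therefore assume that $x\in[0,1)$ and use the notation of Section~\ref{ssec:moves}. We claim that
\begin{equation}\label{eq:goal}
J(\one)\geq\psi(\tau)\,.
\end{equation}

Suppose that $\tau\leq1$. On the compact set $\Omega$ of Lemma~\ref{lem:fast}, consider the continuous function
\[Q(p)=J(p)-\frac{\psi(\tau)}{2-\tau}\big(2\|p\|_1-G(p)\big)\,.\]
By Lemma~\ref{lem:move}(ii), a fast move does not decrease $Q$. Among the minimizers of $Q$, choose $p$ with $\|p\|_1$ as small as possible. If $p$ were nonzero, Lemma~\ref{lem:fast} would give a minimizer with smaller norm. Hence $p=0$, and $Q\geq Q(0)=0$ throughout $\Omega$. Let $p^*\in\Omega$ be the state whose first $m+1$ entries are 1. Then $G(p^*)\leq G(\one)=t$, so by Lemma~\ref{lem:move}(i),
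\[J(\one)\geq J(p^*)\geq\frac{\psi(\tau)}{2-\tau}\big(2m+2-t\big)=\psi(\tau)\,.\]

Suppose that $\tau>1$. On the compact set $\Omega$ of Lemma~\ref{lem:slow}, consider
\[Q(p)=J(p)-\frac{\psi(\tau)}{\tau}G(p)\,.\]
By Lemma~\ref{lem:move}(iii), a slow move does not decrease $Q$. Among the maximizers of $Q$, choose $p$ with $\|p\|_1$ as large as possible. Lemma~\ref{lem:slow} shows that $p=\one$. Let $p^*\in\Omega$ be the state whose last $N-m$ entries are 0. Then $G(p^*)\leq2m$, and $J(p^*)\geq J(0)=0$ by Lemma~\ref{lem:move}(i). So $Q(\one)\geq Q(p^*)$ gives
\[J(\one)\geq\frac{\psi(\tau)}{\tau}\big(t-2m\big)=\psi(\tau)\,.\]
This proves (\ref{eq:goal}) in both cases.

Given $\ell[1]$, the objects $z[1]$ and $x[1]$ determine each other. The chain rule, together with (\ref{eq:line}), (\ref{eq:position}), and (\ref{eq:goal}), now yields
\begin{align*}
h\big((x,ax+b)[1]\big)&\geq H(z[1])\\
&=H(z[1]\,|\,\ell[1])+H(\ell[1])-H(\ell[1]\,|\,z[1])\\
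&=h(x[1]\,|\,\Lambda[1])+\tfrac12\big(t+J(\one)\big)\\
&\geq h(x[1]\,|\,\Lambda[1])+m+\varphi_s(\tau)\,.
\end{align*}
By Lemma~\ref{lem:trunc}, this says that
\[\lim_{r\to\U}\frac{K_r(x,ax+b)-K_r(x|a,b)}{r}\geq\Phi(s,t)\,.\]
The ultrafilter $\U$ was arbitrary, and it may be chosen to contain a sequence of precisions along which this ratio tends to its limit inferior. The restated theorem follows.

The form given in Section~\ref{sec:intro} follows because $\dim(x|a,b)\geq\dim^{a,b}(x)$. For its last assertion, recall that $\dim^{a,b}(x)=1$ for almost every $x$, and note that $\Phi(1,t)=m+\min\{\tau,1\}$.
\end{proof}

\section{An Application to Furstenberg Sets}\label{sec:app}

\subsection{The Point-to-Set Principle}

We pass from points to sets by means of the following characterization of classical Hausdorff dimension.

\begin{thm}\label{thm:p2s}
\textup{(J. Lutz and N. Lutz~\cite{LutLut18})}
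For every $d\geq1$ and $E\subseteq\R^d$,
\[\dim_H(E)=\min_{A\subseteq\N}\,\sup_{z\in E}\,\dim^A(z)\,.\]
\end{thm}

Every line in $\R^n$ has the form $\{(x,ax+b):x\in\R\}$ after a permutation of the coordinates. The parameters $(a,b)\in\R^{2n-2}$ thus give finitely many smooth charts covering the space of lines, and the Hausdorff dimension of a family of lines is the largest dimension that it has in any of these charts.

\subsection{Furstenberg Sets of Lines in $\R^n$}

We can now settle the Furstenberg problem for lines. No measurability is required of the set or of the family of lines.

\begin{thm}\label{thm:furstenberg}
Let $n\geq2$, $s\in(0,1]$, and $t\in(0,2n-2]$, and write $t=2m+\tau$ with $m$ an integer and $\tau\in(0,2]$. Every $(s,t)$-Furstenberg set $E\subseteq\R^n$ satisfies
\[\dim_H(E)\geq m+\min\Big\{s+\tau,\,\frac{3s+\tau}{2},\,s+1\Big\}\,,\]
and there is an $(s,t)$-Furstenberg set in $\R^n$ for which equality holds.
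\end{thm}
\begin{proof}
The right side is $s+\Phi(s,t)$. After permuting coordinates, we may assume that there is a set $\mathcal{L}\subseteq\R^{2n-2}$ with $\dim_H(\mathcal{L})\geq t$ such that, for each $(a,b)\in\mathcal{L}$, the set
\[S_{a,b}=\{x\in\R:(x,ax+b)\in E\}\]
has Hausdorff dimension at least $s$. Let $A$ be an oracle that attains the minimum for $E$ in Theorem~\ref{thm:p2s}, and let $0<\ve<\min\{s,t\}$. Applying Theorem~\ref{thm:p2s} to $\mathcal{L}$ and then to $S_{a,b}$, we find $(a,b)\in\mathcal{L}$ and $x\in S_{a,b}$ with
\begin{equation}\label{eq:choice}
\dim^A(a,b)>t-\ve\qquad\text{and}\qquad\dim^{A,a,b}(x)>s-\ve\,.
\end{equation}
By Theorem~\ref{thm:main} relative to $A$, and the monotonicity of $\Phi$,
\[\dim_H(E)\geq\dim^A(x,ax+b)\geq s-\ve+\Phi(s-\ve,t-\ve)\,.\]
Letting $\ve\to0$ proves the inequality.

For equality we use the natural product example. There is a planar $(s,\tau)$-Furstenberg set $E_0$ of dimension $s+\varphi_s(\tau)$. It is given by a product set or by Wolff's grid construction~\cite{Wolf99}, depending on the parameters; see~\cite[Section 1]{RenWan23}. Let $\mathcal{L}_0$ be its family of lines. Since $m\leq n-2$, we may regard $E=E_0\times\R^m$ as a subset of $\R^n$.

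Consider all lines in $\R^2\times\R^m$ whose projection to $\R^2$ is a line in $\mathcal{L}_0$. Each of them meets $E$ in an affine copy of the intersection of its projection with $E_0$, and that copy has dimension at least $s$. In suitable charts, this family is the product of $\mathcal{L}_0$ with $\R^{2m}$. Taking a product with $\R^j$ adds exactly $j$ to Hausdorff dimension. So the family has dimension at least $\tau+2m=t$, and $\dim_H(E)=s+\varphi_s(\tau)+m$.
\end{proof}

The same example shows that no better function can replace $\Phi$ in Theorem~\ref{thm:main}, in the following sense.

\begin{cor}\label{cor:sharp}
For all $n\geq2$, $s\in(0,1]$, $t\in(0,2n-2]$, and $\ve>0$, there exist $A\subseteq\N$, $a,b\in\R^{n-1}$, and $x\in\R$ such that $\dim^A(a,b)>t-\ve$, $\dim^{A,a,b}(x)>s-\ve$, and
\[\dim^A(x,ax+b)\leq s+\Phi(s,t)\,.\]
\end{cor}
\begin{proof}
Let $E$ attain equality in Theorem~\ref{thm:furstenberg}, and choose $A$, $a$, $b$, and $x$ as in (\ref{eq:choice}). Then $\dim^A(x,ax+b)\leq\dim_H(E)=s+\Phi(s,t)$.
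\end{proof}

\section{Conclusion}

Theorem~\ref{thm:main} shows that, for arbitrary families of lines, the extremal behavior in every dimension is already visible in the plane. Two directions remain. The first is the case of $k$-planes with $1<k<n-1$, which lies between Theorem~\ref{thm:furstenberg} and the hyperplane results of~\cite{CsoStu26,Nie26}. Our two shear estimates cover the ranges $\tau\leq1$ and $\tau>1$ precisely because a planar line has two parameters, and a further idea seems to be needed when there are more. The second concerns families of lines that point in separated directions or avoid concentrating in subspaces, as in the Kakeya problem~\cite{WanZah25}. Larger bounds are expected for such families, and it would be interesting to know whether interleaving precisions can help to prove them.

\appendix
\section{Technical Appendix}

\subsection{Basic Properties of Rates}

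\begin{proof}[Proof of Lemma~\ref{lem:rates}]
For (i), let $j\leq j'\leq r$. The truncation $X_r\uhr j$ can be computed from $X_r\uhr j'$ and $j$. Conversely, $X_r\uhr j'$ is specified by $X_r\uhr j$ and $d(j'-j)+O(\log r)$ further bits. Since $X$ is bounded, $X_r\uhr0$ takes only finitely many values.

For (ii), the maps $f_r$ are uniformly Lipschitz on bounded sets. So $Y_r\uhr j$ is one of $O(1)$ grid points within distance $O(2^{-j})$ of $f_r(X_r\uhr j)$.

For (iii), changing $\gamma$ by at most $\ve$ changes
\[K\big(X_r\uhr\lfloor\beta r\rfloor\,\big|\,X_r\uhr\lfloor\gamma r\rfloor,w_r\big)\]
by at most $d\ve r+O(\log r)$, by the argument for (i). For most $r$, this complexity divided by $r$ is within $\ve$ of its limit at every point of a finite $\ve$-net in $[0,\beta]$. It is then within $O(\ve)$ of its limit at every $\gamma\in[0,\beta]$.

For (iv), split $\theta$ into tuples $\theta'$ and $\theta''$ with $k'$ and $k''$ entries. Then
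\[k'+k''=h(\theta''|w)+h(\theta'|\theta'',w)\leq k''+h(\theta'|\theta'',w)\,,\]
so $\theta'$ is random given $(\theta'',w)$. If $w$ determines $u$ and $v$, then
\[0\leq h(u|v)-h(u|v,\theta)=h(\theta|v)-h(\theta|u,v)\leq k'+k''-h(\theta|w)=0\,.\qedhere\]
\end{proof}

\subsection{Discarding Information}

\begin{proof}[Proof of Lemma~\ref{lem:lower}]
By continuity, there is a $\rho\in[0,1]$ with $h(X[\rho])=t$. Run in parallel all programs of length $K(X_r\uhr r\,|\,X_r\uhr\lfloor\rho r\rfloor)$ on the input $X_r\uhr\lfloor\rho r\rfloor$, and let $D_r$ be the first one that outputs $X_r\uhr r$. This search requires only $X_r\uhr r$ and $O(\log r)$ further bits, so $X[1]$ determines $D$. Also, $(X[\rho],D)$ determines $X[1]$, and $h(D)\leq h(X[1]\,|\,X[\rho])=h(X[1])-t$. Hence
\[t\leq h(X[1])-h(D)=h(X[1]\,|\,D)=h(X[\rho]\,|\,D)\leq t\,.\]
It follows that $h(X[\gamma]\,|\,D)=t$ for $\gamma\geq\rho$. For $\gamma\leq\rho$,
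\[h(X[\gamma])\geq h(X[\gamma]\,|\,D)\geq h(X[\rho]\,|\,D)-h(X[\rho]\,|\,X[\gamma])=h(X[\gamma])\,.\qedhere\]
\end{proof}

\subsection{A Geometric Observation}

\begin{proof}[Proof of Observation~\ref{obs:trans}]
Choose $i$ so that $|\xi^i|$ is as large as possible. If $|\zeta|\geq2k|\xi^i|$, then $|\zeta+\vartheta\cdot\xi|\geq|\zeta|/2$ for every $\vartheta\in\Theta_r^k$, and $|\zeta|$ is comparable to $|(\xi,\zeta)|$. The fraction is then zero unless $\omega/|(\xi,\zeta)|$ exceeds a positive constant, in which case the bound is trivial.

Otherwise, $|\xi^i|$ is comparable to $|(\xi,\zeta)|$. Once the other entries of $\vartheta$ are fixed, the condition $|\zeta+\vartheta\cdot\xi|\leq\omega$ confines $\vartheta^i$ to an interval of length $2\omega/|\xi^i|$. Such an interval contains at most a $2\omega/|\xi^i|+2^{-r}$ fraction of $\Theta_r$.
\end{proof}

\end{document}
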